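\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sft}{\mathsf t}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfo}{\mathsf o}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfX}{\mathsf X}
\newcommand{\sfY}{\mathsf Y}
\newcommand{\de}{\,\mathrm d}
\DeclareMathOperator{\gap}{gap}
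\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Greedy allocation on high-dimensional tori]{Dissipative Stochastic Schemes and the Polylogarithmic Gap of Greedy Allocation on High-Dimensional Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 60K35, 68W20; Secondary: 60J27, 47H06}
\keywords{Graphical balanced allocation, power of two choices, stochastic Euler schemes, dissipative barycenter, Gaussian free field.}

\begin{document}

\begin{abstract}
In greedy graphical allocation, each ball selects a random edge of a graph and goes to its less loaded endpoint. A prediction of Peres, recorded by Bansal and Feldheim, implies that on high-dimensional grids the gap between the largest and the smallest load is polylogarithmic in the number $n$ of vertices, whereas the known bounds are polynomial. We prove that on the discrete torus of dimension $d\ge11$ the gap is $O((\log n)^{p_d})$, uniformly in the number of balls, with $p_d\to1$ as $d\to\infty$. The same holds on vertex-transitive graphs with volume growth of degree $d$. The proof treats the process as a stochastic Euler scheme with dissipative barycenter and quantifies the dissipation between two of its runs.
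\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of greedy two-choice allocation on graphs that are far from being expanders. We regard the process as an explicit stochastic Euler scheme whose mean velocity is dissipative. We deduce that, in high dimension, all the loads stay within a polylogarithmic distance of each other, however many balls are thrown.

\subsubsection*{Greedy allocation on the torus.}
Let $G$ be a connected regular graph with $n$ vertices, initially empty. At each step an edge is drawn uniformly at random and a ball is added to its less loaded endpoint, ties being broken by a fair coin. We write $\sfY^m$ for the vector of loads after $m$ steps, and we are interested in
\[\gap(\sfY^m)=\max_v\sfY^m(v)-\min_v\sfY^m(v).\]
On the complete graph this is the two-choice process of \cite{ABKU,BCSV}; the graphical version goes back to \cite{KP}. Peres, Talwar and Wieder \cite{PTW} proved that the gap is $O(\beta^{-1}\log n)$ for every $m$, where $\beta$ is the edge expansion of $G$. On the torus $\Z_L^d$ of fixed dimension $d$, this gives $O(n^{1/d}\log n)$.

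The true order is expected to be much smaller. As reported by Bansal and Feldheim \cite[Section 1]{BF}, Peres suggested that the gap agrees, up to a factor $\log n$, with that of the Gaussian free field on $G$. They single out the consequence that the greedy rule should have a polylogarithmic gap on high-dimensional grids.

To our knowledge, no subpolynomial bound was available for the greedy rule on tori of any fixed dimension. The polylogarithmic bounds of \cite{BF,O2} are for different, nonlocal strategies. The papers \cite{ANS,Kr} treat a linear model, in which the two endpoints average their loads. For the greedy rule itself, Okechukwu \cite{O1} recently obtained lower bounds, including one of order $\sqrt n$ on the cycle.

Our main result, Theorem \ref{thm:main}, shows that on $\Z_L^d$ with $d\ge11$
\begin{equation}\label{eq:intro}
\sup_{m\ge0}\E\gap(\sfY^m)\le C_d(\log n)^{p_d},\qquad\text{where }\lim_{d\to\infty}p_d=1.
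\end{equation}
The left-hand side is at least of order $\log n$ \cite{BF}, so the exponent is asymptotically optimal. For all sufficiently large $d$, \eqref{eq:intro} also confirms the prediction with the stated factor $\log n$ (Corollary \ref{cor:torus}). Our method does not reach the dimensions $2\le d\le10$, nor arbitrary graphs.

\subsubsection*{A stochastic Euler scheme with dissipative barycenter.}
If time is normalized so that $n$ balls arrive per unit time, the mean velocity (or barycenter) of the process at a configuration $x$ is
\begin{equation}\label{eq:bary}
b_x(v)=1+\frac1D\sum_{w\sim v}\sign\big(x(w)-x(v)\big),
\end{equation}
where $D$ is the degree. Since $D(1-b_x)$ is a subgradient of the total variation at $x$, the field $b$ is dissipative.

Our starting point is the idea of Cavagnari, Savar\'e and Sodini \cite[Section 5]{CSS} that dissipativity of the barycenter alone controls a stochastic Euler scheme, no matter how irregularly the fluctuations depend on the state, and that it is best exploited by coupling two runs of the scheme with each other. In \cite{CSS} the step size vanishes and the time horizon is fixed, so it is enough that two runs do not drift apart. Here the step size is fixed and the horizon is infinite, and we have to prove that two runs approach each other at a definite rate.

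\subsubsection*{Strict dissipation between two runs.}
We compare an old run $X$ with a younger run $Y$, started from a flat configuration and driven by the same edges. The difference $X-Y$ is a pile of extra balls, and we want to show that its top is eroded.

Conditionally on the path of a run, the law of one extra ball evolves by local averages on the oriented edges (Proposition \ref{prop:lift}). This plays the role that the Helffer--Sj\"ostrand representation \cite{HS} has for reversible interface models. The influence of a single ball is also central in \cite{O1}, where it is shown to spread at most diffusively. We claim no priority for the representation; what we need from it is a \emph{lower} bound on the spreading.

The difficulty is that the averaging degenerates where the loads are steep. We overcome it with a third, freshly started run. By dissipativity of the barycenter, any given vertex is often a pronounced local minimum of this run. At such a moment, either the old run also has a strict local minimum there, and the averaging is nondegenerate, or the two runs disagree, and their distance decreases. Both effects have a finite budget. This forces the pile to erode in polynomial time (Theorem \ref{thm:erosion}). In dimension $d\ge11$, erosion is faster than the creation of large-scale fluctuations, and an induction on the time scale gives \eqref{eq:intro}.

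\medskip\noindent
\textbf{Plan of the paper.} Section \ref{sec:prel} fixes the notation and the coupling. Section \ref{sec:apriori} derives a priori estimates from the barycenter. In Section \ref{sec:lift} we describe the motion of an extra ball. The erosion estimate and the main theorem are proved in Section \ref{sec:main}, and Section \ref{sec:ex} applies them to tori and related graphs. Two auxiliary lemmas are collected in Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:prel}
Throughout, $G=(V,E)$ is a connected, simple, vertex-transitive graph with $n\ge3$ vertices and degree $D$. We fix $o\in V$ and denote by $U(v,\rho)$ the closed ball for the graph distance. We assume that, for some $d\ge11$ and $\kappa\ge1$,
\begin{equation}\label{eq:growth}
\kappa^{-1}\rho^d\le|U(o,\rho)|\le\kappa\rho^d\quad\text{for every }1\le\rho\le\diam G.
\end{equation}
Then $2\le D\le\kappa$, and the upper bound holds for all $\rho\ge1$. The positive constants $c,C,C_0,\dots$, as well as the meaning of ``large'', depend only on $d$ and $\kappa$.

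For $x\in\R^V$ we set
\[\hat x:=x-\frac1n\sum_vx(v),\qquad\TV(x):=\sum_{\{v,w\}\in E}|x(v)-x(w)|.\]
The symmetric stochastic matrix $\Pi_\rho$ averages over balls of radius $\rho$. Its entries are at most $\kappa\rho^{-d}$ if $1\le\rho\le\diam G$, while $\Pi_\rho\hat x=0$ if $\rho\ge\diam G$.

\subsection{Runs of the scheme and their comparison}
An \emph{arrow} is an ordered pair $a=(v,w)$ of adjacent vertices. The \emph{star} $\St(v)$ consists of the $2D$ arrows containing $v$. The \emph{target} of $a=(v,w)$ in the configuration $x\in\Z^V$ is
\[\sft_x(a):=v\ \text{ if }x(v)\le x(w),\qquad\sft_x(a):=w\ \text{ otherwise}.\]
A step of the greedy process adds a ball to the target of a uniformly chosen arrow.

\begin{definition}[Runs]
Let the arrows ring according to independent Poisson processes of rate $1/D$, with natural filtration $(\cF_t)_{t\ge0}$. The \emph{run} started from $x\in\Z^V$ at time $s$ is the process which equals $x$ at time $s$ and, at each later ring, receives a ball at the current target of the ringing arrow. We reserve the letter $Y$ for the run started from $0$ at time $0$, and we write $n\tau_t$ for the number of rings in $[0,t]$.
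\end{definition}
All runs use the same rings. A run in the state $x$ receives a ball at $v$ at the rate $b_x(v)\in[0,2]$ given by \eqref{eq:bary}. We have $\hat Y_t=Y_t-\tau_t$, and $\E Y_t(v)=t$ by transitivity.

\begin{lemma}\label{lem:comp}
Let $X,X'$ be two runs and $\delta:=X-X'$. If a ringing arrow has target $v$ in $X$ and target $w\ne v$ in $X'$, then $\delta(w)\ge\delta(v)+1$ before the ring, and the ring moves one unit of $\delta$ from $w$ to $v$. All other rings leave $\delta$ unchanged. Hence $\max\delta$, $-\min\delta$ and $\sum_v\phi(\delta(v))$, for any convex $\phi$, are nonincreasing in time.
\end{lemma}
\begin{proof}
We have $X(v)\le X(w)$ and $X'(w)\le X'(v)$. Ties are resolved in the same way in both runs, so one of the two inequalities is strict. The remaining assertions follow.
\end{proof}

A \emph{chain} of length $k$ is a sequence of $k$ rings, at increasing times, such that any two consecutive arrows contain vertices at distance at most $1$. It \emph{begins} (resp.\ \emph{ends}) at $v$ if its first (resp.\ last) arrow contains $v$.

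\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $k\ge C_0t$, a given time interval of length $t$ contains a chain of length at least $k$ beginning or ending at a given vertex with probability at most $2e^{-k}$.
\item Let $X,X'$ be started from $x,x'$ at time $s$. If $x(v)\le x'(v)$ and $X_t(v)>X'_t(v)$, then $[s,t]$ contains a chain which begins at some $w$ with $x(w)>x'(w)$, ends at $v$, and has length at least $\dist(v,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expected number of chains of integer length $k$ beginning at a given vertex is at most $(Ct)^k/k!$, and likewise for chains ending there. This gives (1). By Lemma \ref{lem:comp}, a vertex can enter $\{X>X'\}$ only at a ring of an arrow joining it to this set. Going backwards in time gives (2).
\end{proof}

\section{Dissipativity of the barycenter and a priori estimates}\label{sec:apriori}
We use the dissipativity of $b$ through the identity
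\begin{equation}\label{eq:diss}
\sum_v\big(b_x(v)-1\big)\,\phi(x(v))=-\frac1D\TV(\phi\circ x)\qquad\text{for nondecreasing }\phi:\R\to\R,
\end{equation}
obtained by grouping the terms of \eqref{eq:bary} by edges. We call $v$ a \emph{pit} of $x$ if $x(w)\ge x(v)+2$ for every $w\sim v$.

\begin{proposition}\label{prop:pit}
For every $v\in V$ and $W\ge2$ we have $\int_0^W\P(v\text{ is a pit of }Y_t)\de t\ge cW$.
\end{proposition}
\begin{proof}
By \eqref{eq:diss},
\[\frac{\mathrm d}{\mathrm dt}\E\sum_v(Y_t(v)-t)^2=n-\frac2D\,\E\TV(Y_t).\]
By transitivity, for every $w$ the average of $\E\sum_{w'\sim w}|Y_t(w')-Y_t(w)|$ over $t\in[0,W-1]$ is therefore at most $D$. Let $M:=2D(D+1)$ and let $t$ be uniform in $[0,W-1]$. With probability at least $1/2$ we have $Y_t\ge Y_t(v)-M$ on $U(v,2)$.

For each $w\sim v$ choose a neighbor $w'\ne v$ of $w$. Independently of $\cF_t$, with probability at least $c$, during $[t,t+1]$ no arrow of $\St(v)$ rings and each $(w,w')$ rings at least $2(M+2)$ times. Two such rings raise $\min\{Y(w),Y(w')\}$ by at least one. On the intersection of the two events, $v$ is a pit of $Y_{t+1}$.
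\end{proof}

\begin{proposition}\label{prop:conc}
Let $\varphi$ be a probability vector on $V$ and $\beta:=\max\varphi$. Then
\begin{equation}\label{eq:mgf}
\E\exp\big(\gamma(\langle\varphi,Y_t\rangle-t)\big)\le\exp(2\gamma^2\beta t)\qquad\text{whenever }|\gamma|\beta\le1.
\end{equation}
In particular, $\P(|\langle\varphi,Y_t\rangle-t|>1)\le2\exp(-1/(8\beta t))$ for $t\ge1$.
\end{proposition}
\begin{proof}
Let $F_s(x)$ be the expectation of $\langle\varphi,X_s\rangle$ for the run $X$ started from $x$ at time $0$. By Lemma \ref{lem:comp}, the runs started from $x$ and $x+\one_v$ always differ by exactly one ball. Thus $\nabla_vF_s(x):=F_s(x+\one_v)-F_s(x)$ belongs to $[0,\beta]$. The Kolmogorov equations give
\[\sum_vb_x(v)\nabla_vF_s(x)=\partial_sF_s(x)=\E\langle\varphi,b_{X_s}\rangle\le2.\]
The martingale $s\mapsto F_{t-s}(Y_s)$ jumps by $\nabla_vF_{t-s}$ at rate $b(v)$. Its exponential compensator grows at the rate
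\[\sum_vb(v)\big(e^{\gamma\nabla_vF}-1-\gamma\nabla_vF\big)\le\gamma^2\sum_vb(v)(\nabla_vF)^2\le2\gamma^2\beta,\]
which proves \eqref{eq:mgf}. For the last assertion take $\gamma=\pm1/(4\beta t)$.
\end{proof}

The next estimate combines \eqref{eq:mgf} with the hyperbolic cosine potential of \cite{PTW}. For $R\ge1$ we set
\[S(R):=R^{d+2}\ \text{ if }R<\diam G,\qquad S(R):=+\infty\ \text{ otherwise}.\]

\begin{proposition}\label{prop:apriori}
For every $R\ge1$, finite $t\le S(R)$ and $k\ge0$, we have $\P(|\hat Y_t(o)|>k)\le Ce^{-ck/R}$.
\end{proposition}
\begin{proof}
For $y>0$ and $y'\in\R$,
\[|\sinh y-\sinh y'|\ge\frac{\sinh y}{2y}(y-y').\]
This is trivial for $y'\ge y$. On each of the ranges $[0,y]$, $[-y,0]$ and $(-\infty,-y]$ it follows from the monotonicity of $\sinh(y)/y$ on $(0,\infty)$. Averaging in $y'$ and using the symmetry $y\to-y$, we get for every $y\in\R^V$ and $v\in V$
\[\cosh y(v)\le\cosh\big(2\Pi_Ry(v)\big)+4\sum_w\Pi_R(v,w)|\sinh y(v)-\sinh y(w)|.\]
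Indeed, the first term suffices if $|\Pi_Ry(v)|\ge|y(v)|/2$, and otherwise the second term is at least $|\sinh y(v)|$.

Let $\gamma:=1/(32DR)$, $\Gamma:=\sum_v\cosh(\gamma\hat Y(v))$ and $\Gamma':=\sum_v\cosh(2\gamma\Pi_R\hat Y(v))$. By Lemma \ref{lem:poincare}, $\Gamma\le\Gamma'+8R\TV(\sinh\gamma\hat Y)$. A Taylor expansion and \eqref{eq:diss} then yield
\[\frac{\mathrm d}{\mathrm dt}\E\Gamma\le-\frac\gamma D\E\TV(\sinh\gamma\hat Y)+3\gamma^2\E\Gamma\le-\gamma^2\E\Gamma+4\gamma^2\E\Gamma'.\]
If $R\ge\diam G$, then $\Gamma'=n$. Otherwise we write $\Pi_R\hat Y_t=(\Pi_RY_t-t)-(\tau_t-t)$ and apply \eqref{eq:mgf} to both terms, obtaining $\E\Gamma'\le n\exp(32\gamma^2\kappa R^{-d}t)\le Cn$. In both cases $\E\Gamma\le Cn$ up to time $S(R)$. We conclude by transitivity and Markov's inequality.
\end{proof}

\section{An extra ball and its lifting to arrows}\label{sec:lift}
Let $Z$ be the run started from $z$, and let $v\in V$. By Lemma \ref{lem:comp}, the run started from $z+\one_v$ has the form $Z_t+\one_{\xi^v_t}$. We call $\xi^v$ the \emph{extra ball} started at $v$.

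\begin{definition}[Averaging along a run]
A time-dependent function $f_t$ on the arrows is \emph{averaged along $Z$} if it changes only as follows. When $Z$ receives a ball at $w$, the values of $f$ on the arrows that had target $w$ just before are replaced by their arithmetic mean. We denote by $\sfa_t(w)$ the oscillation (maximum minus minimum) of $f_t$ on $\{a:\sft_{Z_t}(a)=w\}$, with $\sfa_t(w):=0$ if this set is empty.
\end{definition}

\begin{proposition}\label{prop:lift}
Let $\zeta_v$ be the first time at which $Z$ receives a ball at $v$. Let $f^v_{\zeta_v}$ be the uniform probability vector on the arrows that had target $v$ just before $\zeta_v$, and let $f^v$ be averaged along $Z$ afterwards. Then $\xi_t^v=v$ for $t<\zeta_v$, and
\begin{equation}\label{eq:lift}
\P\big(\xi^v_t=w\mid Z_s,\ s\le t\big)=\sum_{a:\ \sft_{Z_t}(a)=w}f^v_t(a)\qquad\text{on }\{t\ge\zeta_v\}.
\end{equation}
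\end{proposition}
\begin{proof}
The path of $Z$ records the ring times and the vertices $w_1,w_2,\dots$ that receive the balls. Given this information, the ringing arrows are independent, and the $i$-th one is uniform among the arrows whose current target is $w_i$.

Consider a ring of an arrow $a$ which takes $Z$ from $x$ to $x+\one_w$. Raising a vertex other than the target of an arrow does not change that target. Hence the extra ball stays where it is if it is not at $w$. If it is at $w$, it moves to $\sft_{x+\one_w}(a)$. The conditional mass at $w$ is thus split equally among the arrows with old target $w$, and each share goes to the new target of its arrow. All other arrows keep their targets. This proves \eqref{eq:lift} at time $\zeta_v$ and shows that every later ring preserves it.
\end{proof}

Averaging dissipates every convex functional. As in Nash's argument \cite{Nash}, an entropy converts this fact into an $\ell^1$ estimate.

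\begin{lemma}\label{lem:entropy}
Let $1\le N\le Q$, $Q\ge2$, and let $\Lambda\subset V$ satisfy $|\Lambda|\le Q$. Let $f_s\ge0$ be $\cF_s$-measurable with total mass at most $N$, and let $f$ be averaged along $Z$ after time $s$. Then
\[\E\int_s^{s+t}\sum_{w\in\Lambda}\sfa_{t'}(w)\de t'\le CN\sqrt{t\log Q}.\]
\end{lemma}
\begin{proof}
The function $\Phi(y):=y\log(1+Qy)$ is nonnegative on $[0,\infty)$ and satisfies $\Phi''(y)\ge(y+Q^{-1})^{-1}$. Moreover $\sum_a\Phi(f_s(a))\le3N\log Q$. Put $h_t(w):=Q^{-1}+\max_{\St(w)}f_t$. A ball at $w$ lowers $\sum_a\Phi(f(a))$ by at least $\sfa(w)^2/(4h(w))$, and it arrives at rate at least $1/D$ when $\sfa(w)>0$. Therefore
\[\E\int_s^\infty\sum_w\frac{\sfa_{t'}(w)^2}{h_{t'}(w)}\de t'\le CN\log Q.\]
Since $\sum_{w\in\Lambda}h(w)\le3N$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Strict dissipation and the polylogarithmic gap}\label{sec:main}
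\begin{definition}[Scales]\label{def:scales}
Let $\sigma:=12.6/(d+2)<1$. For large $R$ we set
\[\lambda:=R^{6/5},\qquad K:=\lceil R^{1.01}\rceil,\qquad T:=R^{12.5},\qquad Q:=R^{14d},\qquad\Lambda_i:=U(o,iR^{13})\quad(i>0),\]
so that $|\Lambda_3|\le Q$. We denote by $B=B(R)$ the least integer $B\ge\log R$ such that
\[\P\big(|\hat Y|\le B\text{ on }[0,T]\times\Lambda_3\big)\ge1-Q^{-11}.\]
\end{definition}

\begin{remark}\label{rem:B}
Let $u:=13\log Q$ and $k\ge0$. If $\P(|\hat Y_t(o)|>k)\le e^{-u}$ for all $t\le T+1$, then $B(R)\le k+2u$. Indeed, by monotonicity in time,
\[|\hat Y_t(v)|\le\max\{|\hat Y_i(v)|,|\hat Y_{i+1}(v)|\}+\tau_{i+1}-\tau_i\qquad\text{for }t\in[i,i+1].\]
Since $\P(\tau_1>u+2)\le e^{-u}$, a union bound over the integers $i\le T+1$ and over $v\in\Lambda_3$ proves the assertion. As $T+1\le S(R^\sigma)$, Proposition \ref{prop:apriori} gives in particular
\begin{equation}\label{eq:Bapriori}
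B(R)\le CR^\sigma\log R\le R\le K.
\end{equation}
\end{remark}

The following theorem is the core of the paper. If the difference of two runs has height at most $K$ and its averages at scale $\lambda$ remain small, then it is eroded to height $O(B)$ within time $T$.

\begin{theorem}[Erosion]\label{thm:erosion}
Let $R$ be large and $\eps\in\{-1,1\}$. Let $X$ be the run started at time $0$ from $x\in\Z^V$, where $|x|\le K$ on $V$ and $\eps x\le0$ outside $\Lambda_1$. Set $\delta:=\eps(X-Y)$ and assume that
\begin{equation}\label{eq:hyp}
\P\big(\Pi_\lambda\delta\le2B\text{ on }[0,T]\times\Lambda_2\big)\ge1-Q^{-10}.
\end{equation}
Then $\P(\max_V\delta_T\le2800\,dB)\ge1/2$.
\end{theorem}

We first prepare the proof. By Lemma \ref{lem:comp}, $|\delta|\le K$ at all times. Let
\[\ell:=\frac{\lambda K}B,\qquad W:=\ell B^3R^{0.1},\qquad T_1:=(\ell W)^2R^{0.01},\qquad t_0:=C_1B.\]
A \emph{round} is an interval $[r,r+2T_1]\subset[0,T]$ with $r\in2T_1\Z$. Let $\cE$ be the event that:
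\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $|\hat Y|\le B$ on $[0,T]\times\Lambda_3$, and $\Pi_\lambda\delta\le2B$ on $[0,T]\times\Lambda_2$;
\item\label{E2} no chain in $[0,T]$ of length at least $R^{12.8}$ begins or ends in $\Lambda_3$;
\item\label{E3} $\tau_{T_1/2}>3K$ and, for every round, $\tau_{r+t_0}-\tau_r\ge3B$ and no chain in $[r,r+t_0]$ of length at least $C_2B$ begins in $\Lambda_3$.
\end{enumerate}
Recall that $B\ge\log R$ and $\P(\tau_t\le t/2)\le e^{-ct}$. By Lemma \ref{lem:local} we can fix $C_1$, and then $C_2$, so that $\P(\cE^c)\le Q^{-9}$. On $\cE$, the same lemma gives $\{\delta_t>0\}\subset\Lambda_{3/2}$ for all $t\le T$.

We call a round \emph{good} if $\P(\cE^c\mid\cF_r)\le Q^{-4}$. Within a round, $\P_r$ and $\E_r$ denote conditioning on $\cF_r$, and $N_j:=|\{\delta_r>j\}|$. Independently of the rings, we draw $s$ uniformly in $[r+T_1/2,r+T_1]$, then $t$ uniformly in $[s,s+W]$, and finally $\Theta$ uniformly among the three times $r+t_0$, $s$, $t$.

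\begin{proposition}[Erosion of one level]\label{prop:level}
Consider a good round and an integer $j\ge10B$. Let $z\in\Z^V$ be $\cF_r$-measurable and satisfy
\begin{equation}\label{eq:between}
\delta_r\wedge j\le\eps(z-Y_r)\le\delta_r\wedge(j+1).
\end{equation}
Let $A$ be the set of vertices $v$ such that $z+\one_v$ also satisfies \eqref{eq:between}. Let $Z$ be the run started from $z$ at time $r$, with extra balls $\xi^v$. Say that a vertex $w$ is \emph{deep} at a given time if $\eps(Z(w)-\tau)\le j-2B$ at that time. Then
\[\sum_{v\in A}\P_r\big(\cE\cap\{\xi^v_\Theta\text{ is deep at time }\Theta\}\big)\ge\frac1\ell\Big(c|A|-CR^{-0.1}N_{j-7B}\Big).\]
\end{proposition}
\begin{proof}
Write $N:=|A|$ and $N':=N_{j-7B}$. Since $A\subset\{\delta_r>j\}$ and $\{\delta_r>0\}\subset\Lambda_{3/2}$, we may assume $1\le N\le N'\le Q$. With the notation of Proposition \ref{prop:lift}, let
\[A':=\{v\in A:\zeta_v\le r+t_0\},\qquad f:=\sum_{v\in A'}f^v\quad\text{from time }r+t_0\text{ on}.\]
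Then $f$ has mass $|A'|$ and is averaged along $Z$. We denote by $\sfo(v)$ the oscillation of $f$ on the whole star $\St(v)$, and by $\sfm$ the mass of $f$ on the arrows whose target in $Z$ is deep. By \eqref{eq:lift},
\begin{equation}\label{eq:mass}
\E_r\sfm_s\le\sum_{v\in A}\P_r(\xi_s^v\text{ is deep}),\qquad\E_r\sfm_t\le\sum_{v\in A}\P_r(\xi_t^v\text{ is deep}).
\end{equation}

\textit{Claim 1}: on $\cE$, during the round, the extra balls and the arrows in the support of $f$ stay in $\Lambda_2$, and $f\le C_2B$. Moreover, for $v\in A\setminus A'$, the extra ball $\xi^v$ is deep at time $r+t_0$.

\textit{Proof of claim 1}: the extra balls and the support of $f$ propagate along chains beginning in $A$, so the first assertion follows from \ref{E2}.

Next, build $f$ during $[r,r+t_0]$ by adding each $f^v$ at time $\zeta_v$. A ball at $w$ changes only values in $\St(w)$, and the new values exceed the old maximum on $\St(w)$ by at most $\one_A(w)$. By induction, a positive value $f(a)$ is at most the length of some chain in $[r,r+t_0]$ that begins in $A$ and whose last ball lands on a vertex of $a$. By \ref{E3}, $f\le C_2B$ at time $r+t_0$, and averaging preserves this bound.

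Finally, let $v\in A\setminus A'$, so that $\xi^v=v$ and $Z(v)=z(v)$ at time $r+t_0$. If $\eps=1$, then
\[z(v)=Y_r(v)+j\le\tau_r+B+j\le\tau_{r+t_0}+j-2B,\]
so $v$ is deep. If $\eps=-1$, there is no such $v$. Indeed $Z\ge Y-j-1$, with equality at $(r,v)$, and $Y(v)$ increases during $[r,r+t_0]$ by \ref{E1} and \ref{E3}.

\smallskip
\textit{Claim 2}: we have
\[\E_r\sum_{v\in\Lambda_2}\sfo_s(v)\le\frac C\ell\big(R^{-0.004}N+R^{-0.1}N'\big)+C\,\E_r\sfm_t.\]

\textit{Proof of claim 2}: we start two more runs at time $s$. The run $Y''$ starts from the constant $\lfloor\tau_s\rfloor$. The run $Y'$ starts from $\lfloor\tau_s\rfloor$ on $\Lambda_3$ and from $Y_s$ elsewhere. On $\cE$, Lemmas \ref{lem:comp} and \ref{lem:local} show that, up to time $T$, we have $|Y'-Y|\le B+1$ on $V$ and $Y'=Y''$ on $\Lambda_{5/2}$.

For given $s$, the pits of $Y''$ are independent of $\cF_s$. Proposition \ref{prop:pit} therefore gives
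\begin{equation}\label{eq:insert}
c\,\E_r\sum_{v\in\Lambda_2}\sfo_s(v)\le\E_r\sum_{v\in\Lambda_2}\sfo_t(v)\one_{\{v\text{ is a pit of }Y''_t\}}+\E_r\sum_{v\in\Lambda_2}|\sfo_t(v)-\sfo_s(v)|.
\end{equation}
A ball at $w$ arrives at rate at most $2$ and changes the values of $f$ on $\St(w)$ by at most $\sfa(w)$. Averaging over $s,t$ and applying Lemma \ref{lem:entropy} on $\Lambda_3$, we obtain
\begin{equation}\label{eq:slow}
\E_r\sum_{v\in\Lambda_2}\big(|\sfo_t(v)-\sfo_s(v)|+\sfa_t(v)\big)\le CWN\sqrt{\frac{\log Q}{T_1}}\le\frac{CR^{-0.004}N}\ell.
\end{equation}

Consider now the energy
\[H:=\sum_{w\in V}\big(\eps(Z(w)-Y'(w))-j+5B\big)_+^2,\]
which is nonincreasing by Lemma \ref{lem:comp}. On the $\cF_s$-measurable event that $|\hat Y_s|\le B$ on $\Lambda_3$, the same lemma and \eqref{eq:between} give
\[H_s\le\sum_w\big(\eps(Z_s(w)-Y_s(w))-j+7B\big)_+^2\le(7B+1)^2N'.\]
Call an arrow \emph{dissipative} if its ringing would lower $H$ by at least $1$. Each arrow rings at rate $1/D$, so the number $k_t$ of dissipative arrows at time $t$ satisfies
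\begin{equation}\label{eq:budget}
\E_r[\one_\cE k_t]\le CB^2N'/W.
\end{equation}

Suppose that $\cE$ occurs and that $v\in\Lambda_2$ is a pit of $Y''_t$, hence of $Y'_t$. Every arrow of $\St(v)$ then has target $v$ in $Y'_t$. If one of them has target $w\ne v$ in $Z_t$, the values of $Z_t-Y'_t$ at $v$ and $w$ differ by at least $2$. Since $|Y'-\tau|\le2B+1$ on $\Lambda_3$, we have $\eps(Z-Y')-j+5B\ge1$ at every vertex of $\Lambda_3$ that is not deep. Such an arrow is therefore dissipative, unless both $v$ and $w$ are deep. This leaves three possibilities:
\begin{itemize}
\item all arrows of $\St(v)$ have target $v$ in $Z_t$, and then $\sfo_t(v)=\sfa_t(v)$;
\item $\St(v)$ contains a dissipative arrow, and then we use $\sfo_t(v)\le C_2B$;
\item all arrows of $\St(v)$ have deep targets in $Z_t$, and then we use $\sfo_t(v)\le\sum_{a\in\St(v)}f_t(a)$.
\end{itemize}
On $\cE$, the first sum on the right-hand side of \eqref{eq:insert} is thus at most
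\[\sum_{v\in\Lambda_2}\sfa_t(v)+2C_2Bk_t+2\sfm_t.\]
On $\cE^c$ it is at most $2N$. The claim follows from \eqref{eq:slow}, \eqref{eq:budget} and $B^3/W=R^{-0.1}/\ell\ge Q^{-4}$.

\smallskip
\textit{Claim 3}: on $\cE$ we have $|A'|\le C\ell\big(\sfm_s+\sum_{v\in\Lambda_2}\sfo_s(v)\big)$.

\textit{Proof of claim 3}: let $\Sigma:=\{\delta_s\le j-4B\}$. We know that $\delta_s\ge-K$, that $\delta_s\ge6B$ outside $\Sigma$, and that $\Pi_\lambda\delta_s\le2B$ on $\Lambda_2$. Together with \eqref{eq:Bapriori}, this gives
\[\Pi_\lambda\one_\Sigma\ge\frac{4B}{K+6B}\ge\frac B{2K}\qquad\text{on }\Lambda_2.\]

We check that the star of each $v\in\Sigma\cap\Lambda_2$ contains an arrow with a deep target. We have $\eps(X_s(v)-\tau_s)\le j-3B$, and $\eps Z\le\eps X$ by \eqref{eq:between} and Lemma \ref{lem:comp}. Thus $v$ is deep. If $\eps=1$, the target of any arrow of $\St(v)$ is no higher than $v$, and so it is deep. If $\eps=-1$, note that
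\[X_s(v)\ge\tau_s-B-K>K\ge x(v),\]
so $X$ has received a ball at $v$. The last such ball came from an arrow whose other vertex $w$ satisfies $X_s(w)\ge X_s(v)-1$. Hence $w$ is deep as well, and $(v,w)$ has a deep target.

Now let $g(v):=\min_{\St(v)}f_s$. Both $g$ and $\sfo_s$ vanish outside $\Lambda_2$. Adjacent stars intersect, so $\TV(g)\le D\sum_v\sfo_s(v)$. Each arrow belongs to two stars, so $\sum_vg(v)\ge|A'|/D-\sum_v\sfo_s(v)$. By Lemma \ref{lem:poincare},
\[\frac B{2K}\sum_vg(v)\le\langle\Pi_\lambda g,\one_\Sigma\rangle\le\sum_{v\in\Sigma}g(v)+2\lambda\TV(g)\le2\sfm_s+C\lambda\sum_v\sfo_s(v),\]
which proves the claim.

\smallskip
By Claim 1,
\[N\le\E_r[\one_\cE|A'|]+\sum_{v\in A}\P_r(\xi^v_{r+t_0}\text{ is deep})+NQ^{-4}.\]
Claims 2 and 3 and \eqref{eq:mass} then give
\[N\le CR^{-0.004}N+CR^{-0.1}N'+C\ell\sum_{v\in A}\P_r(\xi^v_\Theta\text{ is deep}).\]
For large $R$ the first term on the right is absorbed. Intersecting the events in the last sum with $\cE$ costs at most $C\ell NQ^{-4}\le CR^{-0.1}N'$.
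\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erosion}]
Let
\[\alpha:=\frac{\log R}{100B},\qquad\phi(y):=(e^{\alpha y}-1)_+,\qquad\Psi:=\sum_v\phi(\delta(v)),\qquad\omega_j:=(e^\alpha-1)e^{\alpha j}.\]
The process $\Psi$ is nonincreasing, and $\Psi_r=\sum_{j\ge0}\omega_jN_j$ at the beginning of a round.

Fix a good round. For $z\in\Z^V$ let
\[F(z):=\E_r\sum_v\phi\big(\eps(Z_\Theta(v)-Y_\Theta(v))\big),\]
where $Z$ is started from $z$ at time $r$. Set $x^j:=Y_r+\eps(\delta_r\wedge j)$. Then $F(x^0)=0$ and $x^K=X_r$, so that
\[\E_r\Psi_{r+2T_1}\le F(X_r)=\sum_{j=0}^{K-1}\big(F(x^{j+1})-F(x^j)\big).\]

Fix $j$. The configurations satisfying \eqref{eq:between} are $z_J:=(x^j\wedge x^{j+1})+\one_J$, with $J\subset\{\delta_r>j\}$. By Lemma \ref{lem:comp}, their runs satisfy $\eps(Z-Y)\le j+1$. For $v\in\{\delta_r>j\}\setminus J$, the extra ball $\xi^v$ therefore contributes at most $\omega_j$ to $\eps(F(z_J+\one_v)-F(z_J))$. If $\cE$ occurs and the extra ball is deep, then $\eps(Z-Y)\le j-B$ at its position, and its contribution is at most $e^{-\alpha B}\omega_j\le\omega_j/2$. Hence
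\[\eps\big(F(z_J+\one_v)-F(z_J)\big)\le\omega_j\big(1-\tfrac12P_v(J)\big),\]
where $P_v(J)$ is the probability appearing in Proposition \ref{prop:level} for $z=z_J$ if $j\ge10B$, and $P_v(J):=0$ otherwise.

Let $J_\theta$ contain each vertex of $\{\delta_r>j\}$ independently with probability $\theta$. We differentiate $\E F(z_{J_\theta})$ in $\theta$, as in Russo's formula \cite{Russo}, and discard the nonnegative terms $P_v(J_\theta\setminus\{v\})$ with $v\in J_\theta$. This gives
\[F(x^{j+1})-F(x^j)\le\omega_j\Big(N_j-\frac12\int_0^1\E\sum_{v\in\{\delta_r>j\}\setminus J_\theta}P_v(J_\theta)\de\theta\Big),\]
where the expectation is over $J_\theta$. For $j\ge10B$, Proposition \ref{prop:level} bounds the integral from below by $(cN_j-CR^{-0.1}N_{j-7B})/\ell$. Moreover,
\[\sum_{j\ge10B}\omega_jN_{j-7B}\le R^{0.07}\Psi_r,\qquad\sum_{0\le j<10B}\omega_jN_j\le R^{0.1}Q.\]
Summing over $j$, we find that in every good round
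\begin{equation}\label{eq:round}
\E_r\Psi_{r+2T_1}\le\Big(1-\frac c\ell\Big)\Psi_r+\frac C\ell R^{0.1}Q.
\end{equation}

Since $\ell T_1=\lambda^5K^5BR^{0.21}$, the number $I$ of rounds satisfies $I/\ell\ge R^{0.2}K/B$. As $\Psi_0\le Qe^{\alpha K}$, it follows that $(1-c/\ell)^I\Psi_0\le1$. Iterating \eqref{eq:round}, we obtain
\[\E\big[\Psi_T\one_{\{\text{all rounds are good}\}}\big]\le CR^{0.1}Q.\]
By Doob's maximal inequality, all rounds are good with probability at least $1-Q^{-5}$. Hence $\Psi_T\le Q^2-1$ with probability at least $1/2$. On this event $\max\delta_T\le2\alpha^{-1}\log Q=2800\,dB$.
\end{proof}

Repeated attempts at erosion allow us to replace an old run by a much younger one. For $\eps=\pm1$ we set
\[q^\eps(S,k):=\sup\big\{\P(\eps\hat Y_t(o)>k):0\le t\le S,\ t<\infty\big\}.\]

\begin{proposition}\label{prop:rec}
For large $R$, every $k\ge0$ and $\eps=\pm1$,
\[q^\eps\big(S(R),\,k+3000\,dB(R)\big)\le q^\eps\big(R^{12.6},k\big)+\exp(-R^{0.005}).\]
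\end{proposition}
\begin{proof}
It suffices to consider a time $t$ with $R^{12.6}<t\le S(R)$. Let $I:=\lfloor R^{0.1}\rfloor$, $s_i:=t-(I-i)T$ and $x_i:=Y_{s_i}-\lfloor\tau_{s_i}\rfloor$. We call an index $0\le i<I$ \emph{regular} if $|x_i|\le K$ on $\Lambda_3$ and
\[\P\big(|\Pi_\lambda\hat Y|\le4\text{ on }[s_i,s_{i+1}]\times\Lambda_2\bigm|\cF_{s_i}\big)\ge1-Q^{-11}.\]
We call it \emph{successful} if $\eps\hat Y_{s_{i+1}}\le2900\,dB$ on $\Lambda_{1/2}$.

\smallskip
\textit{Claim 1}: all indices are regular with probability at least $1-\exp(-R^{0.009})$.

\textit{Proof of claim 1}: the bound on $x_i$ follows from Proposition \ref{prop:apriori} and a union bound. If $\lambda\ge\diam G$, then $\Pi_\lambda\hat Y=0$. Otherwise $t\le R^{d+2}$, and $\lambda^d/R^{d+2}\ge R^{0.2}$ because $d\ge11$. By Proposition \ref{prop:conc}, at any integer time up to $t+1$, both $\Pi_\lambda Y(v)$ and $\tau$ are within $1$ of that time, except with probability $4\exp(-cR^{0.2})$. Monotonicity in time then gives $|\Pi_\lambda\hat Y|\le4$ at the intermediate times. We conclude by a union bound and Markov's inequality.

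\smallskip
\textit{Claim 2}: given $\cF_{s_i}$, a regular index $i$ is successful with probability at least $1/3$.

\textit{Proof of claim 2}: at time $s_i$, start a run $\tilde Y$ from $0$, and a run $X$ from the configuration equal to $x_i$ on $\Lambda_1$ and to $-\eps K$ elsewhere. By Lemma \ref{lem:local}, except with conditional probability $e^{-R}$, we have throughout $[s_i,s_{i+1}]$
\[\eps X\le\eps(Y-\lfloor\tau_{s_i}\rfloor)\ \text{ on }\Lambda_{5/2},\qquad X=Y-\lfloor\tau_{s_i}\rfloor\ \text{ on }\Lambda_{1/2}.\]
Except with probability $Q^{-11}$, we also have $|\tilde Y-(\tau-\tau_{s_i})|\le B$ on $[s_i,s_{i+1}]\times\Lambda_3$. By regularity, with conditional probability at least $1-Q^{-10}$,
\[\eps\Pi_\lambda(X-\tilde Y)\le B+5\le2B\qquad\text{on }[s_i,s_{i+1}]\times\Lambda_2.\]
This is \eqref{eq:hyp} after a time shift. Theorem \ref{thm:erosion} then gives $\eps\hat Y_{s_{i+1}}\le2800\,dB+B+1$ on $\Lambda_{1/2}$, with conditional probability at least $1/3$.

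\smallskip
By the two claims, there is a successful index except with probability $\exp(-R^{0.009})+(2/3)^I$. Let $i$ be the first one, so that $s_{i+1}$ is a stopping time. Let $Y^*$ be the run started from $0$ at time $s_{i+1}$. We compare $Y$ with $Y^*+\eps\max_{\Lambda_{1/2}}(\eps Y_{s_{i+1}})$ by Lemma \ref{lem:local}. Except with probability $e^{-R}$, this gives
\[\eps\hat Y_t(o)\le2900\,dB+\eps\hat Y^*_t(o).\]
Since $t-s_{i+1}\le R^{12.6}$, the last term exceeds $k$ with conditional probability at most $q^\eps(R^{12.6},k)$.
\end{proof}

We can now bound the gap.

\begin{theorem}\label{thm:main}
Let $G$ be a connected vertex-transitive graph with $n\ge3$ vertices satisfying \eqref{eq:growth} with $d\ge11$, and set
\[p=p_d:=\frac{\log(6000\,d+1)}{\log\big((d+2)/12.6\big)}.\]
There exists $C=C(d,\kappa)$ such that, for every number of balls $m\ge0$ and every $u\ge0$,
\begin{equation}\label{eq:main}
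\P\Big(\gap(\sfY^m)>C\big((\log n)^p+u^p\big)\Big)\le e^{-u}.
\end{equation}
In particular $\sup_m\E\gap(\sfY^m)\le C(\log n)^{p_d}$. Moreover $p_d\to1$ as $d\to\infty$.
\end{theorem}
\begin{proof}
Note that $p>1$ and $\sum_{l\ge1}\sigma^{lp}=1/(6000\,d)$.

\smallskip
\textit{Claim 1}: if $u$ is large, $R\ge u^{400}$ and $t\le S(R)$, then
\begin{equation}\label{eq:tail}
\P\Big(|\hat Y_t(o)|>3000\,d\sum_{l\ge0:\ R^{\sigma^l}\ge u^{400}}B\big(R^{\sigma^l}\big)+5u\,B\big(u^{32(d+2)}\big)\Big)\le e^{-u}.
\end{equation}

\textit{Proof of claim 1}: since $R^{12.6}=(R^\sigma)^{d+2}\le S(R^\sigma)$, we can apply Proposition \ref{prop:rec} successively at all the scales $R^{\sigma^l}\ge u^{400}$. The error terms add up to at most $Ce^{-u^2}$. We are left with times up to $u^{400(d+2)}=R_*^{12.5}$, where $R_*:=u^{32(d+2)}$. For these we use Lemma \ref{lem:boost} at the scale $R_*$, with $i=\lceil2u\rceil$. Taking both signs into account, the total probability is at most $2(Ce^{-u^2}+4^{-u}+e^{-R_*})\le e^{-u}$.

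\smallskip
\textit{Claim 2}: $B(R)\le C(\log R)^p$ for all large $R$.

\textit{Proof of claim 2}: let $R_0$ be such that all the preceding statements hold for $R\ge R_0$. Put $u:=13\log Q=182\,d\log R$. Since $p>1$, there is $R_1\ge R_0$ such that, for $R\ge R_1$, this $u$ is admissible in Claim 1 and
\[R_0\le u^{400}\le u^{32(d+2)}\le R^\sigma,\qquad7u\big(32(d+2)\log u\big)^p\le\tfrac12(\log R)^p.\]
For such $R$, Remark \ref{rem:B} and \eqref{eq:tail} at the scale $R^\sigma$ give
\[B(R)\le3000\,d\sum_{l\ge1:\ R^{\sigma^l}\ge R_0}B\big(R^{\sigma^l}\big)+7u\,B\big(u^{32(d+2)}\big).\]
Hence, if $B(\cdot)\le M(\log\cdot)^p$ on $[R_0,R^\sigma]$, then $B(R)\le M(\log R)^p$. By \eqref{eq:Bapriori}, the bound holds on $[R_0,R_1]$ for some $M=M(d,\kappa)$. By induction on $i$, it holds on $[R_0,R_1^{\sigma^{-i}}]$ for every $i$.

\smallskip
Let now $u\ge0$. We apply \eqref{eq:tail} with $u':=u+\log(2n)+C$ in place of $u$ and with $R:=\max\{\diam G,(u')^{400}\}$, so that $S(R)=\infty$. Claim 2 and a union bound over $V$ give
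\begin{equation}\label{eq:cont}
\P\Big(\gap(Y_t)>C\big((\log n)^p+u^p\big)\Big)\le\tfrac12e^{-u}\qquad\text{for every }t\ge0.
\end{equation}

It remains to pass to a fixed number of balls. By \eqref{eq:cont}, the laws of $\hat Y_t$ are tight on the countable set $\{\hat x:x\in\Z^V\}$. A limit point $\pi$ of their time averages is invariant for $\hat Y$ and satisfies \eqref{eq:cont}. The total ring rate is constant, so $\pi$ is also invariant for the centered discrete chain. Let $\sfX^m$ be the discrete chain with $\hat\sfX^0$ of law $\pi$, driven by the same arrows as $\sfY^m$. Lemma \ref{lem:comp} gives $\gap(\sfX^m-\sfY^m)\le\gap(\sfX^0)$, and therefore
\[\gap(\sfY^m)\le\gap(\sfX^m)+\gap(\sfX^0).\]
Both terms on the right satisfy \eqref{eq:cont}, which proves \eqref{eq:main}. The bound on the expectation follows by integration, and $p_d\to1$ is clear from the formula.
\end{proof}

\section{Examples}\label{sec:ex}
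\subsection{Discrete tori and the Gaussian free field}
The nearest-neighbor torus $\Z_L^d$, $L\ge3$, satisfies \eqref{eq:growth} with $\kappa$ depending only on $d$. Let $h$ be the Gaussian free field on it. For $d\ge3$, the effective resistances between distinct vertices are bounded above and below by positive constants. A union bound and Sudakov's minoration then show that $\E\gap(h)$ is of order $\sqrt{\log n}$.

\begin{corollary}\label{cor:torus}
Let $G=\Z_L^d$ with $d\ge11$, $L\ge3$, and let $n=L^d$. Then
\[c_d\log n\le\sup_{m\ge0}\E\gap(\sfY^m)\le C_d(\log n)^{p_d}.\]
If $d$ is so large that $p_d\le3/2$, then
\[c_d\,\E\gap(h)\le\sup_{m\ge0}\E\gap(\sfY^m)\le C_d\log n\ \E\gap(h).\]
\end{corollary}
\begin{proof}
The upper bounds follow from Theorem \ref{thm:main}. The lower bounds follow from the fact that, on a regular graph, every allocation strategy has a gap of order at least $\log n$ with constant probability at some time \cite[Theorem 1.2]{BF}.
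\end{proof}

\subsection{Finite-range neighborhoods and products}
The proof uses the lattice structure only through transitivity and \eqref{eq:growth}. Consider the Cayley graphs of $\Z_L^d$ generated by a fixed finite symmetric subset of $\Z^d$ containing the unit vectors. Consider also the Cartesian products of $\Z_L^d$ with a fixed finite connected vertex-transitive graph. Both families satisfy \eqref{eq:growth} uniformly in $L$. For $d\ge11$, their gap is therefore $O((\log n)^{p_d})$, with the same exponent as for the torus.

\appendix
\section{Technical results}\label{sec:app}
The first lemma is the pseudo-Poincar\'e inequality of Coulhon and Saloff-Coste \cite{CSC}.

\begin{lemma}\label{lem:poincare}
For every $g\in\R^V$ and $\rho\ge1$,
\[\|g-\Pi_\rho g\|_{\ell^1}\le\sum_{v,w}\Pi_\rho(v,w)|g(v)-g(w)|\le2\rho\TV(g).\]
\end{lemma}
\begin{proof}
Split the weight $\Pi_\rho(v,w)$ equally among the geodesics from $v$ to $w$. The resulting measure on paths has mass $n$ and is invariant under automorphisms. Each path has at most $\rho$ steps, so by transitivity the steps leaving any given vertex have total weight at most $\rho$. The middle sum is thus at most $\rho\sum_v\max_{w\sim v}|g(v)-g(w)|\le2\rho\TV(g)$.
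\end{proof}

The second lemma adapts the stopping argument of Hoffmann-J\o rgensen \cite{HJ}. We use the notation of Definition \ref{def:scales}.

\begin{lemma}\label{lem:boost}
For large $R$, every integer $1\le i\le R^{0.1}$ and every $t\le T$,
\[\P\big(|\hat Y_t(o)|>i(B+1)\big)\le2^{-i}+e^{-R}.\]
\end{lemma}
\begin{proof}
Set $\theta_0:=0$. Let $Y^l$ be the run started from $0$ at time $\theta_l$, and let $\theta_{l+1}$ be the first time at which $|\hat Y^l|>B$ somewhere in $\Lambda_3$. A ring changes $\hat Y^l$ by at most $1$, so $|\hat Y^l|\le B+1$ on $[\theta_l,\theta_{l+1}]\times\Lambda_3$. By the strong Markov property and the definition of $B$, we have $\P(\theta_i\le T)\le2^{-i}$.

Except with probability $e^{-R}$, no chain in $[0,T]$ of length at least $R^{12.8}$ ends in $\Lambda_3$. On this event we show, by induction on $l\le i$, that
\[|\hat Y|\le l(B+1)\qquad\text{on }[0,\theta_l\wedge T]\times U\big(o,(i-l)R^{12.9}\big).\]
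Suppose that this holds for $l$ and that $\theta_l<T$. Let $k_-$ and $k_+$ be the minimum and the maximum of $Y_{\theta_l}$ on the $l$-th ball. By Lemma \ref{lem:local}, $Y^l+k_-\le Y\le Y^l+k_+$ on the next ball, up to time $T$. This proves the induction step, and the case $l=i$ gives the lemma.
\end{proof}

\end{document}
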